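# Global weak solutions for arbitrary finite-energy data: the p-Laplace wave equation and the quasilinear thermoelastic plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>2$. We prove that the undamped equation $u_{tt}=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ has a global weak solution satisfying the energy inequality, for every finite-energy datum, on every bounded domain, in every dimension. The same method gives global, exponentially decaying weak solutions of the quasilinear thermoelastic Kirchhoff–Love plate with rotational inertia, with no smallness assumption. The proof combines convex integration at the exact relaxed energy with a rigidity theorem for the case in which there is no energy to spare.

## 1. Introduction

Lasiecka, Pokojovy and Wan [LPW] study the hinged thermoelastic plate
$$
\begin{aligned}
&w_{tt}-\gamma\Delta w_{tt}+\Delta\big(\Delta w+(\Delta w)^3\big)+\alpha\Delta\theta=0,\\
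&\beta\theta_t-\eta\Delta\theta+\mu\theta-\alpha\Delta w_t=0,\qquad w=\Delta w=\theta=0\ \text{ on }\partial\Omega,
\end{aligned}\tag{P}
$$
where $\alpha,\beta,\gamma,\eta,\mu>0$. They prove global existence and exponential decay for small smooth data; see [LPW2] for a version with second sound. For $\gamma=0$ the system is parabolic, and Lasiecka, Maad and Sasane [LMS] obtained decaying weak solutions for large data.

For $\gamma>0$ the energy gives no compactness for $\Delta w$. The large-data problem then meets the same obstacle as the quasilinear wave equation
$$
u_{tt}=\operatorname{div}DW(\nabla u)\ \text{ in }(0,\infty)\times\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad \Omega\subset\mathbb R^d .\tag{W}
$$
Global weak solvability of (W) for $d\ge2$ is a long-standing question, usually traced to J.-L. Lions [Li]. See [ST] for the $p$-Laplacian and [KS] for convex $W$.

To my knowledge, the best previous results are the following.

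* For $d=1$, compensated compactness gives entropy solutions under structural assumptions on $W$ [Di, Sh].
* For $d\ge2$ and large data, there are measure-valued and energy-variational solutions [DST, La], and variational limits that are not known to solve the equation [ST]. Weak solutions exist if viscosity is added [FN].
* Convex integration has produced weak solutions for non-convex $W$ in one dimension [KK], and for particular data in certain elastic systems [MQ].
* For the incompressible Euler equations on the torus, Demmel and Wiedemann [DW] recently constructed weak solutions with the energy inequality for all $L^2$ data. They take convex combinations of subsolutions. That step is unavailable here, because the relaxed energy is not convex.

### Results

We assume throughout that

**(H)** $W\in C^2$ is nonnegative and strictly convex, and $C^{-1}|F|^p-C\le W(F)\le C(1+|F|^p)$ for some $p\in(2,\infty)$.

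A *global weak solution* of (W) is a distributional solution for which $(u,u_t):[0,\infty)\to W^{1,p}_0\times L^2$ is bounded and weakly continuous. Its energy is $E(t)=\int_\Omega \frac12u_t^2+W(\nabla u)$.

**Theorem 1.** *Let $d\ge1$ and let $\Omega\subset\mathbb R^d$ be bounded and open. Let $W(F)=\frac{c_0}2|F|^2+\frac1p|F|^p$, where either $c_0=0$ and $2<p<\infty$, or $c_0>0$ and $2<p\le4$. For all initial data $(u_0,u_1)\in W_0^{1,p}\times L^2$, equation (W) has a global weak solution with*
$$E(t)\le E(0)\qquad\text{for every }t\ge0 .$$

This is the inequality used in weak–strong uniqueness by the relative energy method [DST]. For general $W$, including $\frac1p\sum_i|F_i|^p$, we obtain it up to an arbitrarily small error.

**Theorem 2.** *Let $\Omega$ be as above, assume (H), and let $\omega:(0,\infty)\to(0,1]$ be continuous. For all data in $W_0^{1,p}\times L^2$, equation (W) has a global weak solution with $E(t)\le E(0)+\omega(t)$ for every $t>0$.*

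For (P), put $V=W^{2,4}\cap W_0^{1,4}$ and
$$E(t)=\int_\Omega \tfrac12w_t^2+\tfrac\gamma2|\nabla w_t|^2+\tfrac12(\Delta w)^2+\tfrac14(\Delta w)^4+\tfrac\beta2\theta^2 .$$
A global weak solution has $(w,w_t,\theta)$ bounded and weakly continuous in $V\times H_0^1\times L^2$, and $\theta\in L^2_{\rm loc}([0,\infty);H_0^1)$. It satisfies the heat equation in distributions, and
$$
\frac{d}{dt}\big[(w_t,\psi)+\gamma(\nabla w_t,\nabla\psi)\big]+(S+\alpha\theta,\Delta\psi)=0\qquad(\psi\in V)\tag{1.1}
$$
with $S=\Delta w+(\Delta w)^3$.

**Theorem 3.** *Let $\Omega\subset\mathbb R^d$, $d\le3$, be a smooth bounded domain. For all data in $V\times H_0^1\times L^2$, system (P) has a global weak solution with*
$$E(t)\le E(0)\min\{1,4e^{-\kappa t}\}\qquad\text{for every }t\ge0 .$$
*The rate $\kappa>0$ depends only on $\Omega$, the coefficients, and an upper bound for $E(0)$.*

We do not claim uniqueness or a local entropy inequality. The bound in Theorem 3 does not include the integral of the thermal dissipation.

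### Method

We treat the stress as an independent unknown. Section 2 introduces the energy $\mathcal E$ that oscillations need in order to produce a given mean strain and stress. Sections 3 and 4 show that convex integration, in the tradition of [MS, DS], attains this energy up to an arbitrarily small loss.

Weak limits of suitable approximations satisfy $\int\mathcal E\le E(0)$ (Section 5). When this inequality is strict, we can afford the loss. When it is an equality, the approximations can oscillate only between two strains. Section 6 shows that a conservation law forbids such oscillations. Section 7 treats the plate.

## 2. The relaxed energy

Write $\sigma=DW$ and $p'=p/(p-1)$. A *state* is a triple $Z=(v,F,S)$, where $S$ lies in the same space as $F$.

* For (W), $v=u_t$ and $F=\nabla u$.
* For (P), $v=\sqrt\gamma\,\nabla w_t$, $F=\Delta w$, $W(F)=\frac12F^2+\frac14F^4$ and $p=4$.

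Put
$$h(P)=W(P)+\tfrac12P\cdot\sigma(P).$$
A finitely supported probability measure $\nu$ *represents* $(F,S)$ if $\int(P,\sigma(P))\,d\nu=(F,S)$. In that case define
$$
\begin{aligned}
\mathcal E_\nu(Z)&=\tfrac12(|v|^2-F\cdot S)+\int h\,d\nu\\
&=\tfrac12|v|^2+\int W\,d\nu+\tfrac12\int(P-F)\cdot(\sigma(P)-S)\,d\nu .
\end{aligned}\tag{2.1}
$$
The last integral equals $\frac12\iint(P-P')\cdot(\sigma(P)-\sigma(P'))\,d\nu\,d\nu$. It is therefore positive unless $\nu$ is a Dirac mass. Taking infima over representing measures, set
$$G(F,S)=\inf_\nu\int h\,d\nu,\qquad \mathcal E(Z)=\inf_\nu\mathcal E_\nu(Z)=\tfrac12(|v|^2-F\cdot S)+G(F,S).$$

**Lemma 2.1.** *The function $G$ is finite and convex, and $|G|\le C(1+|F|^p+|S|^{p'})$. Moreover $\mathcal E\ge\frac12|v|^2+W(F)$ and $\mathcal E\ge C^{-1}|S|^{p'}-C$.*

*Proof.* By (H), $|\sigma(P)|\le C(1+|P|^{p-1})$ and $P\cdot\sigma(P)\ge W(P)-W(0)$. In particular $h$ is bounded below. We claim that
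$$
h^\#(A,B):=\sup_P\big(A\cdot P+B\cdot\sigma(P)-h(P)\big)\ge c\,(|A|^{p'}+|B|^p)-C.\tag{2.2}
$$
Let $L=|A|^{1/(p-1)}$. Taking $P=\delta B$ with a fixed small $\delta$ gives $h^\#\ge c|B|^p-L^{p-1}|B|-C$. This proves (2.2) when $|B|\ge ML$, for a large constant $M$.

If $|B|<ML$, take $P=\delta LA/|A|$. Then
$$h^\#\ge\delta L^p-CML(1+\delta^{p-1}L^{p-1})-C(1+\delta^pL^p).$$
Since $p>2$, a small $\delta$ again gives (2.2).

If the graph of $\sigma$ lay in a half-space, $h^\#$ would grow at most linearly along some ray. So the convex hull of the graph is the whole space. Hence $G$ is finite and convex, its Legendre transform is $h^\#$, and (2.2) gives the upper bound. The lower bounds for $\mathcal E$ follow from (2.1) and Jensen's inequality. ∎

On $X=L^2(\Omega)\times L^p(\Omega)\times L^{p'}(\Omega)$ define
$$\mathscr E(Z)=\int_\Omega\mathcal E(Z),\qquad J(Z)=\int_\Omega j(Z),\qquad j(Z)=|S-\sigma(F)|.$$
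The functional $\int G$ is convex and bounded on bounded sets. Hence $\mathscr E$ is Lipschitz on bounded subsets of $X$. Its sublevel sets are bounded. The functional $J$ is uniformly continuous on bounded sets, since $\sigma$ is continuous with growth $p-1<p$.

## 3. Convex integration

A *perturbation* is a state field $Y$ of the following form, with $\varphi,\vartheta,R\in C_c^\infty(\mathbb R^{1+d})$.

* For (W): $Y=(\varphi_t,\nabla\varphi,R)$, where $\varphi_{tt}=\operatorname{div}R$. We put $|Y|_*=\|Y\|_{H^{-1}(\mathbb R^{1+d})}+\sup|\varphi|$.
* For (P): $Y=(\sqrt\gamma\,\nabla\varphi_t,\Delta\varphi,R)$, where
$$\varphi_{tt}-\gamma\Delta\varphi_{tt}+\Delta(R+\alpha\vartheta)=0,\qquad \mathcal H\vartheta=\alpha\Delta\varphi_t,\qquad \mathcal H:=\beta\partial_t-\eta\Delta+\mu .$$
We put $|Y|_*=\|Y\|_{H^{-1}(\mathbb R^{1+d})}+\sup(|\varphi|+|\varphi_t|+|\vartheta|)$.

The support of $Y$ means the union of the supports of $\varphi,\vartheta,R$.

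**Lemma 3.1.** *Let $\hat F\cdot\hat S>0$. There are $\hat v$ with $|\hat v|^2=\hat F\cdot\hat S$, and a phase $\phi=\tau t+\xi\cdot x$ with $\xi\ne0$, with the following property. For every $\zeta\in C_c^\infty$ and every smooth periodic $g$ of mean zero, there are perturbations $Y_N$ supported in $\operatorname{supp}\zeta$ such that*
$$Y_N=\zeta\,g(N\phi)\,(\hat v,\hat F,\hat S)+O(1/N)\ \text{ uniformly},\qquad |Y_N|_*\to0 .$$

*Proof.* Let $g_i$ be a periodic $i$-th primitive of $g$.

For (W), take $\tau=\hat v=(\hat F\cdot\hat S)^{1/2}$, $\xi=\hat F$, and
$$\Psi=(\tau N)^{-2}\zeta\, g_2(N\phi),\qquad\varphi=\hat S\cdot\nabla\Psi,\qquad R=\hat S\,\Psi_{tt}.$$

For (P), take $\gamma\tau^2=\hat S/\hat F$, $|\xi|=1$, $\hat v=\sqrt\gamma\,\tau\hat F\xi$, and
$$\Psi=-\eta^{-1}\hat FN^{-6}\zeta\, g_6(N\phi),\quad\varphi=\mathcal H\Delta\Psi,\quad\vartheta=\alpha\Delta^2\Psi_t,\quad R=\gamma\varphi_{tt}-\mathcal H\Psi_{tt}-\alpha\vartheta .$$

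In both cases the linear equations hold identically, and differentiation gives the stated leading term. The suprema in $|Y_N|_*$ are $O(1/N)$. Also $Y_N\rightharpoonup0$ in $L^2$ with fixed compact support, so $Y_N\to0$ in $H^{-1}$. ∎

**Lemma 3.2.** *Let $Z=(v,F,S)$ be a constant state and let $\nu$ represent $(F,S)$. There is a constant $C_\nu$ with the following property. For every bounded open cylinder $Q=I\times O$ and every $\varepsilon>0$, there is a perturbation $Y$ supported in $Q$ such that $|Y|\le C_\nu$, $|Y|_*\le\varepsilon$, and*
$$\int_O\mathcal E(Z+Y(t))\,dx\le(\mathcal E_\nu(Z)+\varepsilon)|O|\ \ \text{ for all }t\in I,\qquad\int_Qj(Z+Y)\le\varepsilon|Q| .$$

*Proof.* We use induction on the number of atoms. For one atom take $Y=0$.

Otherwise the last integral in (2.1) is positive. So for some atom $P_1$, of mass $\lambda<1$, the vectors $\hat F=P_1-F$ and $\hat S=\sigma(P_1)-S$ satisfy $\hat F\cdot\hat S>0$. Take $\hat Z=(\hat v,\hat F,\hat S)$ from Lemma 3.1. With $s_0=-\lambda/(1-\lambda)$, put
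$$Z_s=Z+s\hat Z,\qquad\nu_s=\nu+s(\delta_{P_1}-\nu),\qquad s_0\le s\le1 .$$
Then $\nu_s$ represents the last two components of $Z_s$. Also $j(Z_1)=0$, and $\nu_{s_0}$ has fewer atoms than $\nu$. Because $|\hat v|^2=\hat F\cdot\hat S$, the function $\ell(s)=\mathcal E_{\nu_s}(Z_s)$ is affine. By definition $\mathcal E(Z_s)\le\ell(s)$.

Choose $g$ of mean zero with values in $[s_0,1]$, equal to $s_0$ or $1$ outside two short intervals per period. Choose $\zeta\in C_c^\infty(Q;[0,1])$ equal to $1$ on an open set of nearly full measure. Put $s(t,x)=\zeta g(N\phi)$. Since $\xi\ne0$,
$$\int_O\ell(s(t,x))\,dx\to\ell(0)|O|=\mathcal E_\nu(Z)|O|\qquad\text{uniformly in }t .$$

For large $N$, the interiors of $\{s=1\}$ and $\{s=s_0\}$ fill nearly all of $Q$. Fill nearly all of the second set with finitely many disjoint cylinders. On each of them take the perturbation given by the induction hypothesis for $(Z_{s_0},\nu_{s_0})$, with a very small tolerance. Let $Y$ be the sum of these perturbations and $Y_N$.

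Then $|Y|$ is bounded in terms of $\nu$ alone. So the $O(1/N)$ term in $Y_N$ changes $\mathcal E$ and $j$ by $o(1)$ uniformly. On every time slice of every small cylinder, the mean of $\mathcal E$ is at most $\ell(s_0)$ plus a small error. Elsewhere $\mathcal E\le\ell(s)+o(1)$. This gives the first inequality.

For the second, $j=o(1)$ on $\{s=1\}$, $j$ has small mean on the small cylinders, and $j$ is bounded on the remaining set, which has small measure. ∎

**Proposition 3.3.** *Let $I$ be a compact interval and $Z\in C(I;X)$, with $\max_I\mathscr E(Z(t))<L$. Let $\delta>0$. There are perturbations $Y_k$ supported in $(\operatorname{int}I)\times\Omega$, with $\sum|Y_k|_*\le\delta$, such that $Z_k=Z+Y_1+\dots+Y_k$ is bounded in $L^\infty(I;X)$ in terms of $L$ and converges in $L^1(I\times\Omega)$. The limit $Z'$ satisfies*
$$S'=\sigma(F')\ \text{ a.e.},\qquad\int_\Omega\tfrac12|v'|^2+W(F')\le L\ \text{ for a.e. }t\in I .$$

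*Proof.* Approximate $Z$ in $X$, uniformly in $t$, by a field $Z^\flat$ that is constant on the cells of a space-time grid intersected with $I\times\Omega$. On each cell apply Lemma 3.2 with a nearly optimal $\nu$, and let $Y$ be the sum of the resulting perturbations. Then, with $\varepsilon$ as small as we like,
$$\mathscr E(Z^\flat+Y)\le\mathscr E(Z^\flat)+\varepsilon\ \text{ at all times},\qquad\int_IJ(Z^\flat+Y)\le\varepsilon,\qquad|Y|_*\le\varepsilon .$$
The first bound keeps $Z^\flat+Y$ in a fixed bounded subset of $X$. By uniform continuity of $\mathscr E$ and $J$ on bounded sets, we can therefore arrange that $\max_I\mathscr E(Z+Y)<L$ and that $\int_IJ(Z+Y)$ is arbitrarily small.

Since $Z+Y\in C(I;X)$, we can iterate. This gives $\mathscr E(Z_k)<L$ and $\int_IJ(Z_k)\le2^{-k}$.

For strong convergence we use the device of [MS]. Extend all fields by zero. Having chosen $Z_k$, take a mollifier $\rho_k$ of radius at most $2^{-k}$ with $\|\rho_k*Z_k-Z_k\|_1\le2^{-k}$. At each later step $i$, take $|Y_i|_*\le 2^{-i}\delta$ so small that $\|\rho_k*Y_i\|_1\le2^{-i}$ for all $k<i$. Then $Z_k$ has a weak limit $Z'$, and
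$$\|Z_k-Z'\|_1\le2^{1-k}+\|\rho_k*Z'-Z'\|_1\to0 .$$
Lemma 2.1 and Fatou's lemma finish the proof. ∎

## 4. Regularization in time

Weak limits are only measurable in time, and averaging can increase the non-convex functional $\mathscr E$. We therefore average only on intervals where the state is almost constant. A mollifier of variable width also appears in [DW].

We shall use the following *gluing principle*. Consider uniformly bounded solutions of one of our linear systems, supported in disjoint compact subintervals of $(0,\infty)$. Their sum converges locally in $L^1$ in time. It is therefore a solution with zero initial data.

**Lemma 4.1.** *Let $X_0\hookrightarrow X_1\hookrightarrow X_3$ and $X_2$ be separable reflexive Banach spaces, and let $\mathcal L:X_2\to X_3$ be bounded and linear. Suppose*
$$U=(u,u_t,S)\in L^\infty(0,\infty;X_0\times X_1\times X_2),\qquad u_{tt}=\mathcal LS .$$
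*Let $\mathcal A\subset(0,\infty)$ be a set of Lebesgue points of $U$, and let $\delta:\mathcal A\to(0,1]$ be any function.*

*Then there are countably many disjoint intervals $I_j=[a_j,b_j]$, with $a_j\in\mathcal A$, that cover almost all of $\mathcal A$. There is also a solution $\tilde U=(\tilde u,\tilde u_t,\tilde S)$ with the same initial data, equal to $U$ outside $\bigcup I_j$, whose restriction to each $I_j$ is continuous. They satisfy*
$$|I_j|+\sup_{I_j}\|\tilde U-U(a_j)\|+\frac1{|I_j|}\int_{I_j}\|U-U(a_j)\|\le\delta(a_j).\tag{4.1}$$

*Proof.* Fix $a\in\mathcal A$ and a small $\lambda>0$, and let $f=\|U-U(a)\|$. The means of $f$ over $[a,a+r]$ tend to zero with $r$. By the weak $(1,1)$ maximal inequality, there are Lebesgue points $b>a$ of $U$, arbitrarily close to $a$, such that the mean of $f$ is at most $\lambda^2$ on every subinterval of $[a,b]$ containing $a$ or $b$.

Let $\rho\in C_c^\infty(-1,1)$ be an even probability density. Put $\rho_1(s)=\int_s^1s'\rho(s')\,ds'$, which also has compact support. For $a<t<b$, set $r(t)=\lambda(t-a)(b-t)/(b-a)$ and
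$$\tilde u(t)=\int u(t+sr)\rho(s)\,ds,\qquad\tilde S(t)=\int S(t+sr)\big[(1+sr')^2\rho(s)+rr''\rho_1(s)\big]ds .$$
Then $\tilde u_t=\int u_t(t+sr)(1+sr')\rho\,ds$. Differentiating again and using
$$\int u_t(t+sr)\,s\rho\,ds=r\int u_{tt}(t+sr)\rho_1\,ds,$$
we get $\tilde u_{tt}=\mathcal L\tilde S$.

Since $|r'|\le\lambda$ and $|rr''|\le\lambda^2$, all three kernels equal $\rho+O(\lambda)$. With $D=\min(t-a,b-t)$ we have $\lambda D/2\le r\le\lambda D$. So the mean of $f$ over $[t-r,t+r]$ is at most $2\lambda$. Hence
$$\|\tilde U-U(a)\|\le C\lambda(1+\|U\|_\infty),$$
and (4.1) holds when $\lambda$ and $b-a$ are small.

The function $\tilde U$ is continuous on $(a,b)$. Since $a$ and $b$ are Lebesgue points, it has limits at both ends, and there $(\tilde u,\tilde u_t)=(u,u_t)$.

The intervals obtained in this way form a Vitali cover of $\mathcal A$. Apply Vitali's theorem and the gluing principle. ∎

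A *subsolution* of (W) is a pair $(u,S)$ with $u\in L^\infty(0,\infty;W_0^{1,p})$, $Z=(u_t,\nabla u,S)\in L^\infty(0,\infty;X)$, and $u_{tt}=\operatorname{div}S$. For a subsolution, $(u,u_t)$ is automatically weakly continuous.

**Proposition 4.2.** *Let $B$ be bounded and continuous on $(0,\infty)$. Suppose a subsolution satisfies $\mathscr E(Z(t))\le B(t)$ a.e., and $S(t)=\sigma(F(t))$ at almost every time of equality. Then (W) has a global weak solution with the same initial data and $E(t)\le B(t)$ for all $t>0$.*

*Proof.* Let $\mathcal A$ be the set of Lebesgue points with $\mathscr E(Z(a))<B(a)$. Choose $\delta(a)$ so small that $\mathscr E<\min_{[a,a+\delta(a)]}B$ on the closed $\delta(a)$-ball about $Z(a)$. Apply Lemma 4.1 with the spaces $W_0^{1,p},L^2,L^{p'},W^{-1,p'}$.

On each $I_j$ apply Proposition 3.3 with $L=\min_{I_j}B$, and glue. Almost every time outside $\bigcup I_j$ is a time of equality. So the result has $S=\sigma(\nabla u)$ a.e., and $E\le B$ a.e. Weak lower semicontinuity extends this bound to all $t>0$. ∎

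## 5. A subsolution with the right energy

Fix an integer $m>d/2+1$ and consider
$$
u_{tt}=\operatorname{div}\sigma(\nabla u)-\sum_{j=2}^m\varepsilon^{2j-2}(-\Delta)^ju .\tag{5.1}
$$
For a solution write
$$v=u_t,\qquad F=\nabla u,\qquad S=\sigma(F),\qquad H=(H_j)_{j=2}^m,\qquad H_j=\varepsilon^{j-1}\nabla^ju .$$
Solutions of (5.1) are always understood to have $F\in L^\infty_{\rm loc}$ and $v,H\in L^2_{\rm loc}$. With $y=(t,x)$, the rescaling $u\mapsto r^{-1}u(y_0+r\,\cdot)$ replaces $\varepsilon$ by $\varepsilon/r$ and preserves the values of $v,F,S,H$.

**Proposition 5.1.** *Assume (H). For all data in $W_0^{1,p}\times L^2$, with energy $E_0$, there is a subsolution with these data such that:*

*(a) $\mathscr E(Z(t))\le E_0$ for a.e. $t$.*

*(b) For almost every $y_0=(t_0,x_0)$ with $\mathscr E(Z(t_0))=E_0$, there is an affine function $\ell$ with*
$$g(P):=h(P)-\ell(P,\sigma(P))\ge0,\qquad K:=\{g=0\}\neq\emptyset,$$
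*and there are solutions of (5.1) on the unit ball of $\mathbb R^{1+d}$, with $\varepsilon_k\to0$ and $v^k$ bounded in $L^2$, such that*
$$H^k\to0\text{ in }L^2,\qquad\operatorname{dist}(F^k,K)\to0\text{ in }L^p,\qquad(F^k,S^k)\rightharpoonup(F,S)(y_0).$$

*Proof.* Approximate the data by $C_c^\infty$ data, and let $\varepsilon_n\to0$ so fast that $\|H^n(0)\|_2\to0$. Extension by zero embeds $H_0^m(\Omega)$ compactly in $C^1$. The Galerkin method therefore gives global solutions $u^n\in L^\infty(0,\infty;H_0^m)$ of (5.1) with
$$E_n(t):=\int_\Omega\tfrac12|v^n|^2+W(F^n)+\tfrac12|H^n|^2\le E_0+o(1).$$
The velocities are uniformly Lipschitz in time with values in $H^{-m}$. So a subsequence converges weakly-$*$ to a subsolution with the given data, and $u^n\to u$ in $L^2((0,T)\times\Omega)$ for every $T$.

Test the equations with $\psi(t)u^n$ and $\psi(t)u$ respectively. In $\mathcal D'(0,\infty)$ this gives
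$$
\int_\Omega|v^n|^2-F^n\cdot S^n-|H^n|^2=\tfrac12\big(\|u^n\|_2^2\big)''\ \longrightarrow\ \tfrac12\big(\|u\|_2^2\big)''=\int_\Omega v^2-F\cdot S .
$$
Now $E_n$ equals half of the left side plus $\int_\Omega h(F^n)+|H^n|^2$.

Pass to a subsequence along which $h(F^n)+|H^n|^2$ and $|v^n|^2$ converge to Radon measures on $(0,\infty)\times\Omega$. Let $\pi$ be the density of the absolutely continuous part of the first limit. Since $h$ is bounded below, we obtain
$$
\int_\Omega\tfrac12(v^2-F\cdot S)+\pi\ dx\le E_0\qquad\text{for a.e. }t.\tag{5.2}
$$

Let $y_0$ be a Lebesgue point of $(F,S)$ at which both limit measures have finite derivatives, the first being $\pi(y_0)$. Let $\ell$ be an affine function supporting $G$ at $(F,S)(y_0)$. Then $g\ge0$, because $h(P)\ge G(P,\sigma(P))$. Along radii whose spheres are null for both measures,
$$
\lim_{r\to0}\lim_{n\to\infty}\frac1{|B_r|}\int_{B_r(y_0)}g(F^n)+|H^n|^2=\pi(y_0)-G(F,S)(y_0).
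$$
Thus $\pi\ge G(F,S)$ a.e., and (5.2) gives (a).

At almost every time of equality in (a), (5.2) forces $\pi=G(F,S)$ a.e. in $\Omega$. A diagonal sequence of rescalings at $y_0$ then has $\varepsilon_k\to0$, $v^k$ bounded in $L^2$, the stated weak limit, and $\int g(F^k)+|H^k|^2\to0$. Since $g$ is continuous and $g\ge c|P|^p-C$, it follows that $K\ne\emptyset$ and $\operatorname{dist}(F^k,K)\to0$ in $L^p$. ∎

**Proof of Theorem 2.** Combine Proposition 5.1(a) with Proposition 4.2, taking $B=E_0+\omega$. ∎

## 6. Rigidity and the exact energy inequality

**Lemma 6.1.** *For $W$ as in Theorem 1, the set $K$ in Proposition 5.1(b) has at most two points. If it has two, they can be labelled so that*
$$
W(P_2)-W(P_1)<\tfrac12\big(\sigma(P_1)+\sigma(P_2)\big)\cdot(P_2-P_1).\tag{6.1}
$$

*Proof.* With $r=|P|$ we have $h=h(r)=c_0r^2+(\frac12+\frac1p)r^p$, and
$$g(P)=h(r)+g(0)-(A+r^{p-2}B)\cdot P$$
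for some vectors $A,B$. Since $g\ge0$,
$$Q(r):=(h(r)+g(0))^2-r^2|A+r^{p-2}B|^2\ge0 .$$
Let $0\ne P\in K$. Then $r$ is a zero of $Q$, necessarily a multiple one. Also $P$ points in the direction of $A+r^{p-2}B\ne0$, so $r$ determines $P$.

The function $Q$ is a linear combination of real powers of $r$. Negative coefficients can occur only at the exponents $2$, $p$ and $2p-2$. Under our assumptions on $c_0$ and $p$, no exponent lies strictly between $2$ and $p$. So the coefficients change sign at most four times.

Descartes' rule of signs holds for real exponents. It shows that $Q$ has at most four positive zeros counted with multiplicity, hence at most two distinct ones. If $0\in K$, then $Dg(0)=0$ gives $A=0$. In that case there are at most two sign changes, and at most one positive zero. Thus $K$ has at most two points, and their norms are different.

Let $r_1=|P_1|<r_2=|P_2|$. The quadratic part of $W$ cancels in (6.1). The left side minus the right side is
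$$\big(\tfrac1p-\tfrac12\big)(r_2^p-r_1^p)+\tfrac12P_1\cdot P_2\,(r_2^{p-2}-r_1^{p-2}).$$
Since $P_1\cdot P_2\le r_1r_2$, this is at most
$$\int_{r_1}^{r_2}r^{p-1}dr-\tfrac12(r_1^{p-1}+r_2^{p-1})(r_2-r_1),$$
which is negative because $r^{p-1}$ is strictly convex. ∎

Inequality (6.1) says that a shock joining $P_1$ and $P_2$ does not conserve energy. The next result shows that solutions of (5.1) with $H\to0$ cannot mix two such strains, however many scales they use.

**Proposition 6.2.** *Assume (H) and (6.1). Let $u^n$ solve (5.1) on the unit ball of $\mathbb R^{1+d}$, with $\varepsilon_n\to0$. Suppose that $v^n$ is bounded in $L^2$, $H^n\to0$ in $L^2$, and $\operatorname{dist}(F^n,\{P_1,P_2\})\to0$ in $L^p$. If $F^n$ converges weakly to a constant, then $F^n\to P_1$ or $F^n\to P_2$ in $L^p$.*

*Proof.* Subtract $P_1\cdot x$ from $u^n$, and replace $W(P)$ by $W(P_1+P)-W(P_1)-\sigma(P_1)\cdot P$. This preserves (5.1) and (H). We may thus assume $P_1=0$, $W(0)=0$ and $\sigma(0)=0$. Put
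$$f=P_2,\qquad a=f\cdot\sigma(f)>0,\qquad e=\sigma(f)/a,\qquad b=a-W(f),\qquad q_0=2b/a-1 .$$
Then $e\cdot f=1$. By (6.1), $a/2<b<a$, so $0<q_0<1$.

A *two-phase sequence* on an open set $O\subset\mathbb R^{1+d}$ is a sequence of solutions of (5.1), defined near any given compact subset of $O$ for large $n$, such that:

* $\varepsilon_n\to0$ and $v^n$ is bounded in $L^2_{\rm loc}$;
* $H^n\to0$ in $L^2_{\rm loc}$;
* $F^n-\chi^nf\to0$ in $L^p_{\rm loc}$, for some indicator functions $\chi^n$.

For such a sequence, $S^n-a\chi^ne\to0$ in $L^{p'}_{\rm loc}$ and $W(F^n)-\chi^nW(f)\to0$ in $L^1_{\rm loc}$.

Steps 1–5 apply to every two-phase sequence. In them we drop the index $n$, all norms are local, and $o_r$ denotes a term that tends to zero in $L^r_{\rm loc}$.

**Step 1. Two conservation laws.** With $F_e=F\cdot e$,
$$
v_t-\operatorname{div}S=\sum_{i=1}^m\varepsilon^{i-1}\operatorname{div}^iA_i,\qquad|A_i|\le|H|,\tag{6.2}
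$$
$$
(vF_e)_t-\operatorname{div}\Big(F_eS+\big(\tfrac12v^2-W(F)\big)e\Big)=\sum_{i=1}^m\varepsilon^{i-1}\operatorname{div}^iB_i,\qquad|B_i|\le C|H|(|H|+|F|).\tag{6.3}
$$
The first is (5.1). For the second, multiply (5.1) by $\varphi\,\partial_eu$, with $\varphi$ a test function, and integrate by parts $j$ times in the $j$-th term. The term in which no derivative falls on $\varphi$ is $\frac12\varphi\,\partial_e|H_j|^2$. By the Leibniz rule, the other terms are products of $\varepsilon^{i-1}\nabla^i\varphi$, $H_j$ and $\varepsilon^{j-i}\nabla^{j-i+1}u$.

To justify this computation, regard (5.1) as a linear equation with constant coefficients and right side $\operatorname{div}S\in L^2_{\rm loc}$. Mollify, compute, and remove the mollification.

**Step 2. There are no oscillations at scale $\varepsilon$.** For $z\in\mathbb R^d$ with $|z|\le\varepsilon$, write $\delta u=u(t,x+z)-u(t,x)$. Then $\delta u=o_p$. Also $\delta F=o_2$, because $\varepsilon\nabla F=H_2$. Hence $\delta\chi=o_r$ for all $r<\infty$, and so $\delta F=o_p$.

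Take the difference of (6.2) and its translate, and test with $\zeta\,\delta u$, where $\zeta\ge0$ is a cutoff:
$$\int\zeta|\delta v|^2=-\int\zeta_t\,\delta v\,\delta u+\int\delta S\cdot\nabla(\zeta\delta u)+\sum_j\int\delta H_j:\varepsilon^{j-1}\nabla^j(\zeta\delta u).$$
The right side tends to zero. Therefore
$$
\delta v=o_2,\qquad\delta\chi=o_r,\qquad\text{uniformly for }|z|\le\varepsilon.\tag{6.4}
$$

Let $U$ be the mollification of $u$ in $x$ at scale $\varepsilon$. By (6.4) and $H=o_2$,
$$
U_t=v+o_2,\qquad\nabla U=\chi f+o_p,\qquad\varepsilon\nabla_{t,x}\nabla U=o_2.\tag{6.5}
$$
Mollify (6.2) and (6.3) in the same way. Their right sides become $\operatorname{div}o_2$ and $\operatorname{div}o_1$. Using (6.4) on the left sides, we get
$$
U_{tt}=\operatorname{div}(a\chi e+o_{p'}),\qquad(v\chi+o_1)_t=\operatorname{div}\big((\tfrac12v^2+b\chi)e+o_1\big).\tag{6.6}
$$

**Step 3. Higher integrability.** Fix a ball $B\Subset O$, and subtract constants so that $U$ is bounded in $H^1(B)$. By (6.5) and (6.6),
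$$\Delta_{t,x}U=\operatorname{div}\big(\chi(ae+f)+R\big),\qquad R=o_{p'} .$$
Let $\phi\in W_0^{1,p'}(B)$ solve $\Delta_{t,x}\phi=\operatorname{div}R$. By Calderón–Zygmund estimates, $\phi\to0$ in $W^{1,p'}(B)$, and $\tilde u=U-\phi$ is bounded in $W^{1,r}_{\rm loc}(B)$ for every $r<\infty$.

By interpolation, $\nabla\tilde u=\chi f+o_r$ for every $r<\infty$. Hence $\nabla_x\phi=o_p$. On small cylinders the spatial means of $\phi$ tend to zero uniformly in $t$, because $\phi\to0$ in $W^{1,1}$. Poincaré's inequality in $x$ then gives $\phi=o_p$.

Testing the first equation in (6.6) with $\zeta\phi$ gives $\int\zeta U_t\phi_t\to0$. Hölder's inequality gives $\int\zeta\tilde u_t\phi_t\to0$. Subtracting, $\phi_t=o_2$. Thus
$$\tilde v:=\tilde u_t=v+o_2,\qquad\tilde v\text{ is bounded in every }L^r_{\rm loc}(B),\ r<\infty .$$

**Step 4. A gap for the volume fraction.** We use the div–curl lemma of Conti, Dolzmann and Müller [CDM] in the following form. On a ball, let $T_n\rightharpoonup T$ and $\nabla\psi_n\rightharpoonup\nabla\psi$ in $L^2$. Suppose that $T_n\cdot\nabla\psi_n$ is equi-integrable, and that $\operatorname{div}T_n\to\operatorname{div}T$ in $(W_0^{1,\infty})^*$. Then $T_n\cdot\nabla\psi_n\to T\cdot\nabla\psi$ in distributions.

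By (6.6) and Step 3, this applies in space-time to $\nabla_{t,x}\tilde u$ and either of the fields
$$(\tilde v,\,-a\chi e),\qquad\big(\tilde v\chi,\,-(\tfrac12\tilde v^2+b\chi)e\big).$$
Pass to a subsequence, denote weak $L^1_{\rm loc}$ limits by bars, and put $q=\bar\chi$. We obtain
$$\overline{v^2}-aq=\bar v^2-aq^2,\qquad\tfrac12\overline{\chi v^2}-bq=\overline{\chi v}\,\bar v-\big(\tfrac12\overline{v^2}+bq\big)q .$$
With $v'=v-\bar v$, these identities read
$$
\overline{v'^2}=aq(1-q),\qquad\overline{\chi v'^2}+q\,\overline{v'^2}=2bq(1-q).\tag{6.7}
$$
Since $\chi\le1$, we get $2bq(1-q)\le(1+q)\,aq(1-q)$. Therefore
$$
q\in\{0\}\cup[q_0,1]\qquad\text{a.e.}\tag{6.8}
$$

**Step 5. If $O=\mathbb R^{1+d}$, then either $q=0$ a.e. or $q\ge q_0$ a.e.**

Write $x=x_1e+x'$ with $x'\perp f$. The limit $\bar u$ satisfies $\nabla\bar u=qf$, so it depends only on $(t,x_1)$. Moreover $q_t=\partial_1\bar v$ and $\bar v_t=a\,\partial_1q$. With $c=\sqrt a$ and $\xi_\pm=x_1\pm ct$, this linear system gives
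$$q=q_-(\xi_-)+q_+(\xi_+),\qquad(q\bar v)_t=\partial_1\big(\tfrac12\bar v^2+\tfrac a2q^2\big).$$

Subtract the last identity from the limit of the second law in (6.6), and use (6.7). With $k=b-a/2>0$, the result is
$$\mathfrak m_t=\partial_1\mathfrak p,\qquad\mathfrak m:=\overline{\chi v}-q\bar v,\qquad\mathfrak p:=aq(1-q)+kq .$$
By Cauchy–Schwarz and (6.7), $|\mathfrak m|\le c\,q(1-q)$. Hence
$$
\partial_{\xi_-}(\mathfrak p+c\mathfrak m)+\partial_{\xi_+}(\mathfrak p-c\mathfrak m)=0,\qquad kq\le\mathfrak p\pm c\mathfrak m\le Cq.\tag{6.9}
$$

Suppose $q$ vanishes on a set of positive measure. After moving a constant from one of $q_\pm$ to the other, both are nonnegative and both vanish on sets of positive measure. By (6.8), both take values in $\{0\}\cup[q_0,1]$.

Let $\zeta(\xi_+,x')\ge0$ be a test function of integral one, concentrated near a Lebesgue point where $q_+=0$. By (6.9), the function
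$$\Pi(\xi_-)=\int(\mathfrak p+c\mathfrak m)\,\zeta\,d\xi_+\,dx'$$
is Lipschitz. If $\zeta$ is sufficiently concentrated, then
$$kq_-\le\Pi\le Cq_-+kq_0/2\qquad\text{a.e.}$$
So $\Pi$ omits the interval $(kq_0/2,kq_0)$, and it takes a value at most $kq_0/2$. By continuity, $\Pi\le kq_0/2$ everywhere, and hence $q_-=0$. By symmetry $q_+=0$.

**Step 6. Choosing a scale.** We return to the given sequence on the unit ball. It is a two-phase sequence, and $\chi^n\rightharpoonup q_*$ for a constant $q_*$. It suffices to exclude $0<q_*<1$. Suppose this holds. Then $q_*\ge q_0$ by (6.8).

Let $M_n(y,r)$ be the mean of $\chi^n$ over $B_r(y)$. By (6.5), there are $l_n\to0$ with $l_n/\varepsilon_n\to\infty$ and $l_n\|\nabla_{t,x}\nabla U^n\|_{L^2(B_{3/4})}\to0$. Using (6.5) again,
$$M_n(\cdot,l_n)-\chi^n\to0\quad\text{in }L^2(B_{1/2}).$$
So the measure of $\{y\in B_{1/2}:M_n(y,l_n)<q_0/2\}$ tends to $(1-q_*)|B_{1/2}|>0$.

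By the weak $(1,1)$ inequality, we can choose points $y_n$ in these sets such that:

* the maximal function of $|v^n|^21_{B_{3/4}}$ at $y_n$ stays bounded;
* the maximal function of $(|F^n-\chi^nf|^p+|H^n|^2)1_{B_{3/4}}$ at $y_n$ tends to zero.

For each fixed small $r$, $M_n(y_n,r)\to q_*\ge q_0$. By continuity in $r$, there is a smallest $r_n>l_n$ with $M_n(y_n,r_n)=q_0/2$, and $r_n\to0$.

The rescalings $r_n^{-1}u^n(y_n+r_n\,\cdot)$ have parameters $\varepsilon_n/r_n\to0$. By the choice of $y_n$, they form a two-phase sequence on $\mathbb R^{1+d}$. Its limit $q$ has mean $q_0/2$ over the unit ball. This contradicts Step 5. ∎

**Proof of Theorem 1.** Take the subsolution from Proposition 5.1, and let $y_0$ be as in part (b). By Lemma 6.1, either $K$ is a single point or Proposition 6.2 applies. In both cases $F^k$ converges strongly in $L^p$. Hence $S(y_0)=\sigma(F(y_0))$. Now apply Proposition 4.2 with $B\equiv E_0$. ∎

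## 7. The plate: proof of Theorem 3

Assume $E_0=E(0)>0$, since otherwise the zero solution works. Let $A$ be the negative Dirichlet Laplacian and $M=1+\gamma A$. Equation (1.1) is equivalent to
$$w_{tt}=\mathcal L(S+\alpha\theta),\qquad\mathcal L=AM^{-1},$$
and $\mathcal L$ is bounded on $L^{4/3}$. Constants below may depend on an upper bound for $E_0$.

**Step 1. Uniform decay of Galerkin approximations.** The eigenfunctions of $A$ span a dense subspace of $L^4$, and hence of $V=A^{-1}L^4$. Approximate the data strongly by finite combinations of eigenfunctions, and solve the Galerkin systems. Omitting the index $N$ on the solutions, put
$$\mathsf K=(Mw_t,w_t),\qquad\mathsf P=\|\Delta w\|_2^2+\|\Delta w\|_4^4,\qquad D=\eta\|\nabla\theta\|_2^2+\mu\|\theta\|_2^2 .$$
Then $E_N'=-D$, so the approximations are global.

We use the usual thermoelastic multipliers (compare [LMS, LPW]):
$$\Lambda_1=\beta(\theta,A^{-1}Mw_t),\qquad\Lambda_2=(Mw_t,w).$$
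The equations give
$$\Lambda_1'=-\alpha\mathsf K-\big((\eta+\mu A^{-1})\theta,Mw_t\big)+\beta\big(\theta,\sigma(\Delta w)+\alpha\theta\big).$$
Using $H_0^1\subset L^4$ and the energy bound, we find
$$
\Lambda_1'\le-\alpha\mathsf K+CD^{1/2}(\mathsf K+\mathsf P)^{1/2}+CD,\qquad\Lambda_2'=\mathsf K-\mathsf P-\alpha(\theta,\Delta w).\tag{7.1}
$$

So $\Lambda=\frac2\alpha\Lambda_1+\Lambda_2$ satisfies $\Lambda'\le-E_N+CD$ and $|\Lambda|\le CE_N$. For small $c>0$, the function $E_N+c\Lambda$ lies between $\frac12E_N$ and $\frac32E_N$, and its derivative is at most $-cE_N$. Hence
$$E_N(t)\le3E_N(0)e^{-\kappa t}.$$
By Helly's theorem, a subsequence of $E_N$ converges pointwise to a nonincreasing function $\bar E\le3E_0e^{-\kappa t}$.

**Step 2. The function $\omega=E_0-\bar E$ is positive for $t>0$.** Suppose $\omega(t_0)=0$ for some $t_0>0$. Then $\int_0^{t_0}D\to0$. Test (7.1) with a nonzero $\psi\ge0$ in $C_c^\infty(0,t_0)$.

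Since $|\Lambda_1|\le CD^{1/2}$, the first relation gives $\int\psi\mathsf K\to0$. Since $|\Lambda_2|\le C\mathsf K^{1/2}$, the second then gives $\int\psi\mathsf P\to0$. Thus $\int\psi E_N\to0$. This contradicts $\bar E=E_0>0$ on $(0,t_0)$.

With $B(t)=E_0\min\{1,4e^{-\kappa t}\}$, we therefore have
$$
B(t)-\bar E(t)\ge\omega(t)e^{-\kappa t}>0,\qquad\omega\text{ nondecreasing}.\tag{7.2}
$$

**Step 3. The weak limit.** Let $(w,\theta,S)$ be a weak limit of $(w_N,\theta_N,\sigma(\Delta w_N))$. It satisfies (1.1) and the heat equation, with the given data. Since $\Delta w_t\in L^\infty H^{-1}$, we have $\theta\in C([0,\infty);L^2)$.

The approximations satisfy
$$E_N=\tfrac12(\mathsf K-\mathsf P)+\int h(\Delta w_N)+\tfrac\beta2\|\theta_N\|_2^2,\qquad\mathsf K-\mathsf P=\tfrac12(Mw_N,w_N)''-\alpha(\nabla\theta_N,\nabla w_N).$$
Since $w_N\to w$ in $C([0,T];H_0^1)$, we can pass to the limit on the right of the second identity. Comparing with (1.1) tested with $w$, we get
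$$\mathsf K-\mathsf P\to(Mw_t,w_t)-(S,\Delta w)\quad\text{in }\mathcal D'(0,\infty).$$
Also $h(P)\ge G(P,\sigma(P))$, and $G$ is convex. By weak lower semicontinuity,
$$
\mathscr E(Z(t))+\tfrac12\|w_t(t)\|_2^2+\tfrac\beta2\|\theta(t)\|_2^2\le\bar E(t)\qquad\text{for a.e. }t.\tag{7.3}
$$

**Step 4. Regularization.** Apply Lemma 4.1 to $U=(w,w_t,\Sigma)$, where $\Sigma=S+\alpha\theta$, with the spaces $V,H_0^1,L^{4/3},L^{4/3}$. Let $\mathcal A$ be the set of Lebesgue points at which (7.3) holds. For a small constant $\delta_0$, choose
$$\delta(a)\le\min\{1,\ \delta_0^2\,\omega(a)^2e^{-(2\kappa+1)a}\}.$$
Take $\delta(a)$ also so small that $B$, and $\theta$ in $L^2$, vary by at most $\delta_0\omega(a)e^{-\kappa a}$ on $[a,a+\delta(a)]$. The resulting intervals $I_j$ cover almost all of $(0,\infty)$.

Let $\tilde\theta$ solve the heat equation with $\tilde w$ in place of $w$ and the same initial datum. Put $\tilde S=\tilde\Sigma-\alpha\tilde\theta$. Then $(\tilde w,\tilde\theta,\tilde S)$ solves both linear equations, and the corresponding state $\tilde Z$ lies in $C(I_j;X)$ for each $j$.

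We may assume from the start that $\kappa$ is so small that the energy estimate for the heat equation gives
$$\|(\tilde\theta-\theta)(t)\|_2^2\le C\int_0^te^{-2\kappa(t-s)}\|\nabla(\tilde w_t-w_t)(s)\|_2^2\,ds .$$
For $t\in I_j$, by (4.1) and the monotonicity of $\omega$, the right side is at most
$$Ce^{-2\kappa a_j}\sum_{a_i\le a_j}e^{2\kappa a_i}\delta(a_i)|I_i|\le C\delta_0^2\,\omega(a_j)^2e^{-2\kappa a_j}.$$
So on $I_j$ the triple $(\tilde Z,\tilde w_t,\tilde\theta)$ stays within $C\delta_0\omega(a_j)e^{-\kappa a_j}$ of $(Z,w_t,\theta)(a_j)$ in $X\times L^2\times L^2$.

Recall that $\mathscr E$ is Lipschitz on bounded sets. For small $\delta_0$, (7.2) and (7.3) give
$$
\max_{I_j}\mathscr E(\tilde Z)+\max_{I_j}\Big(\tfrac12\|\tilde w_t\|_2^2+\tfrac\beta2\|\tilde\theta\|_2^2\Big)<\min_{I_j}B\qquad\text{for every }j.\tag{7.4}
$$

**Step 5. Convex integration.** On each $I_j$ apply Proposition 3.3, with $L$ slightly larger than $\max_{I_j}\mathscr E(\tilde Z)$ and with $\delta$ small. The norm $|\cdot|_*$ controls the changes in $w_t$ and $\theta$ uniformly. So (7.4) gives $E\le B$ a.e. on $I_j$.

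By the energy estimate for the heat equation, the change in $\theta$ has squared $L^2(I_j;H_0^1)$ norm at most $C|I_j|$. Gluing therefore yields a global weak solution of (P) with the given data. Weak lower semicontinuity gives $E(t)\le B(t)$ for every $t$. ∎

## References

[CDM] S. Conti, G. Dolzmann, S. Müller, *The div–curl lemma for sequences whose divergence and curl are compact in $W^{-1,1}$*, C. R. Math. 349 (2011), 175–178.

[Di] R. J. DiPerna, *Convergence of approximate solutions to conservation laws*, Arch. Ration. Mech. Anal. 82 (1983).

[DS] C. De Lellis, L. Székelyhidi Jr., *On admissibility criteria for weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 195 (2010), 225–260.

[DST] S. Demoulini, D. Stuart, A. Tzavaras, *Weak-strong uniqueness of dissipative measure-valued solutions for polyconvex elastodynamics*, arXiv:1109.6686.

[DW] J. Demmel, E. Wiedemann, *Global existence of admissible weak solutions for the incompressible Euler equations*, arXiv:2612.15427.

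[FN] A. Friedman, J. Nečas, *Systems of nonlinear wave equations with nonlinear viscosity*, Pacific J. Math. 135 (1988).

[KK] S. Kim, Y. Koh, *Weak solutions for one-dimensional non-convex elastodynamics*, arXiv:1512.08428.

[KS] K. Koumatos, S. Spirito, *Quasiconvex elastodynamics: weak-strong uniqueness for measure-valued solutions*, arXiv:1707.08368.

[La] R. Lasarzik, *Energy-variational structure in evolution equations*, arXiv:2503.11438.

[Li] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.

[LMS] I. Lasiecka, S. Maad, A. Sasane, *Existence and exponential decay of solutions to a quasilinear thermoelastic plate system*, NoDEA 15 (2008), 689–715.

[LPW] I. Lasiecka, M. Pokojovy, X. Wan, *Global existence and exponential stability for a nonlinear thermoelastic Kirchhoff–Love plate*, arXiv:1612.00798.

[LPW2] I. Lasiecka, M. Pokojovy, X. Wan, *Long-time behavior of quasilinear thermoelastic Kirchhoff–Love plates with second sound*, arXiv:1811.01138.

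[MQ] S. Mao, P. Qu, *Non-uniqueness for the nonlinear dynamical Lamé system*, arXiv:2502.07385; *The null condition in elastodynamics leads to non-uniqueness*, arXiv:2502.07521.

[MS] S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003).

[Sh] J. W. Shearer, *Global existence and compactness in $L^p$ for the quasi-linear wave equation*, Comm. Partial Differential Equations 19 (1994).

[ST] E. Serra, P. Tilli, *A minimization approach to hyperbolic Cauchy problems*, arXiv:1310.6899.
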